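\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath, amssymb}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Conv}{Conv}
\def\Z{\mathbb{Z}}
\def\bO{\mathbf{0}}
\def\cO{\mathcal{O}}
\def\cI{\mathcal{I}}
\def\vP{\vec{P}}
\def\dn{{\downarrow}}

\begin{document}

\title{Branching complexes of precubical sets and computability of concurrent objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asynchronous computability theorem for concurrent objects that may be used any number of times. An object has a lock-free implementation from read/write registers if and only if it is realized by a labeled precubical set in which, at every vertex with $s$ pending operations, the possible responses form an $(s-2)$--connected complex. Weaker connectivity bounds characterize in the same way the objects implementable from $k$--set agreement, from test-and-set and from $m$--process consensus. Among the applications is a finite-state object for two processes that can be implemented for every bounded number of operations, but not for an unbounded number.
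\end{abstract}

\maketitle

\section{Introduction}

Directed algebraic topology describes a concurrent system by a precubical set, or $\square$--set: vertices are states, edges are actions, and cubes record which actions are independent \cite{FGHMR,Pratt}. Much is known about the homotopy theory of these models. For instance, Paliga and Ziemia\'nski \cite{PZ} identified the execution space of the final $\square$--set with the union of the configuration spaces of the plane, and derived from this braid invariants of all $\square$--sets. It is far less clear what the higher homotopy of a $\square$--set says about what can be computed. This paper answers that question for shared memory.

The prototype of such an answer is the Asynchronous Computability Theorem of Herlihy and Shavit \cite{HS}. It describes, in terms of subdivisions of simplicial complexes, the problems that $n$ asynchronous processes can solve by reading and writing when any of them may crash. It applies to \emph{tasks}, in which every process receives one input and produces one output. Its extensions to other models \cite{GKM,KRH,ACN} and its recent piecewise linear form \cite{AP} also concern tasks.

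Counters, queues and allocators, on the other hand, are \emph{long-lived}: a process may use them again and again while others are stalled in the middle of an operation. Such objects have a general theory of specifications \cite{HW,CRR,GLM} and universal constructions from agreement primitives \cite{Herlihy,GG}, and the directed and simplicial descriptions of executions are compared in \cite{GMT}. We know of no earlier topological criterion for their implementability.

Our criterion is stated in terms of \emph{automata} (Definition \ref{d:Aut}). These are $\square$--sets whose edges are labeled by invocations and responses, in which an idle process can always invoke an operation, and doing so never disables anything. An automaton \emph{realizes} an object if every edge path from the initial vertex spells a history permitted by the object. At a vertex $x$ we have the set $S(x)$ of processes waiting for a response. The cubes that start at $x$ and consist of responses form a simplicial complex $B(x)$, the \emph{branching complex}.

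The system is described by an \emph{agreement function} $\alpha$. Besides registers, every set $P$ of processes may use objects that reduce their proposals to at most $\alpha(P)$ different values. An implementation is \emph{lock-free} if infinitely many operations return in every infinite execution. The main result is the following.

\begin{thm}\label{t:Main}
Let $\cO$ be an object for $n$ processes and let $\alpha$ be an agreement function. The following conditions are equivalent.
\begin{enumerate}[\normalfont(a)]
\item $\cO$ has a lock-free implementation in the system with agreement function $\alpha$.
\item $\cO$ is realized by an automaton in which $B(x)$ is $(\alpha(S(x))-2)$--connected for every vertex $x$.
\end{enumerate}
\end{thm}

With $s=|S(x)|$, the most important cases are these.
\begin{center}
\begin{tabular}{ll}
\emph{available objects} & \emph{connectivity of $B(x)$}\\[2pt]
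registers & $s-2$\\
registers and $k$--set agreement & $\min(s,k)-2$\\
registers and test-and-set & $\lceil s/2\rceil-2$\\
registers and $m$--process consensus & $\lceil s/m\rceil-2$
\end{tabular}
\end{center}

The object need not be finite, deterministic or linearizable. When every process performs a bounded number of operations, and in particular for tasks, lock-freedom is the same as wait-freedom. For unbounded use wait-freedom is strictly stronger \cite{HerlihyPRAM}, and we do not characterize it.

\subsection*{Guide to the argument}
To derive (a) from (b), we let the processes walk together through the automaton. They cannot agree on the next edge, but the connectivity of $B(x)$ allows them to choose nested cubes at $x$. The difficulty is that a slow process may choose a cube and reveal its decision much later, when the walk has moved on. The others cannot tell whether such a decision has been made. They therefore carry every cube that might have been decided along the walk, and choose only cubes that contain it. The cubes containing a given one form a cone, so this restriction costs no connectivity (Section \ref{s:Alg}).

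For the converse we record everything that the processes learn during an execution. The consistent collections of such records form a poset, whose upper links are joins of simple complexes and have the required connectivity. We then hide all records except invocations and responses. Lock-freedom makes the hidden part above each vertex finite, and a Morse-type argument transfers the connectivity to $B(x)$ (Section \ref{s:Nec}). Neither direction uses chromatic subdivisions or the theorem of Herlihy and Shavit.

\begin{proof}[Proof of \ref{t:Main}]
Proposition \ref{p:Suff} shows that (b) implies (a), and Proposition \ref{p:Nec} gives the converse.
\end{proof}

The last section contains three applications.
\begin{enumerate}
\item The automaton in (b) can be chosen with all execution spaces empty or contractible. So computability is governed by branching, and puts no constraint on the invariants of execution spaces.
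\item A short connectivity computation gives a long-lived allocation algorithm in every system. For two processes we show that it is optimal, although the one-shot problem is easier.
\item There is a finite-state object for two processes that can be implemented for any bounded number of operations but has no lock-free implementation. The same construction shows that implementability of such objects is undecidable.
\end{enumerate}

\section{Objects and automata}

\subsection*{Connectivity}
Every complex is $(-2)$--connected, and $(-1)$--connected means non-empty. Posets are identified with their order complexes. We use the following standard facts \cite{Bjorner}.
\begin{itemize}
\item The join of a $(k-2)$--connected and an $(l-2)$--connected complex is $(k+l-2)$--connected.
\item If $Y$ arises from $X$ by attaching a cone along a $(k-2)$--connected subcomplex, then the pair $(Y,X)$ is $(k-1)$--connected.
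\item Monotone maps $f\leq g$ between posets are homotopic.
\item A pure shellable complex of dimension $d$ is $(d-1)$--connected.
\end{itemize}

\subsection*{Objects}
The processes are $1,\dotsc,n$. Each has its own set of \emph{invocations} and its own set of \emph{responses}. A \emph{history} is a finite sequence of invocations and responses in which those of each process alternate, beginning with an invocation. An \emph{operation} is an occurrence of an invocation. It is \emph{pending} until the next response of its process.

\begin{df}
An \emph{object} is a non-empty set $\cO$ of histories that is closed under
\begin{itemize}
\item taking prefixes,
\item appending an invocation of a process that has no pending operation,
\item replacing consecutive entries $ee'$ of different processes by $e'e$, unless $e$ is an invocation and $e'$ is a response.
\end{itemize}
\end{df}

These conditions are satisfied by the set of histories of any asynchronous program, see \cite{GLM}.

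\begin{exa}\label{x:Type}
A \emph{sequential type} is a possibly non-deterministic state machine with an initial state, which in every state answers every invocation with a response and a change of state. A \emph{linearization} of a history is a run of the machine that consists of all completed operations, with their responses, and some of the pending ones. It must place $o$ before $o'$ whenever $o$ returns before $o'$ is invoked. The histories that have a linearization form an object \cite{HW}.
\end{exa}

\begin{lem}\label{l:Reorder}
Let $H'\in\cO$ and let $H$ be a history. Assume that their entries are placed on a common time axis, in order, and those of $H$ at distinct moments. If every invocation of $H'$ occurs in $H$ no later than in $H'$, and every response of $H$ occurs in $H'$ no later than in $H$, then $H\in\cO$.
\end{lem}
\begin{proof}
Append to $H'$ the invocations that occur only in $H$, and append to $H$ the responses that occur only in $H'$. The resulting histories $\bar H'\in\cO$ and $\bar H$ have the same entries. A response that precedes an invocation in $\bar H$ also precedes it in $\bar H'$. Hence sorting $\bar H'$ into $\bar H$ by adjacent transpositions uses only permitted exchanges. So $\bar H$ and its prefix $H$ belong to $\cO$.
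\end{proof}

\subsection*{Systems}
An \emph{agreement function} assigns an integer $\alpha(P)$ to every set of processes so that
\[
\alpha(\emptyset)=0,\qquad \alpha(\{p\})=1,\qquad \alpha(P)\leq\alpha(P\cup Q)\leq \alpha(P)+\alpha(Q).
\]
The corresponding system has unboundedly many atomic registers of unbounded size and, for every non-empty $P$, unboundedly many \emph{agreement objects for $P$}. Each process of $P$ may call such an object once, proposing a value. The call terminates and returns a value that has already been proposed, and at most $\alpha(P)$ different values are returned.

For $\alpha(P)=|P|$ the agreement objects are trivial, and $\alpha(P)=\min(|P|,k)$ gives $k$--set agreement. The function $\alpha(P)=\lceil|P|/m\rceil$ gives $m$--process consensus, as one sees by splitting $P$ into groups of at most $m$ processes. For $m=2$ this system is equivalent to the one with test-and-set \cite{AWW}.

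An \emph{implementation} of $\cO$ gives each process a deterministic program, with no restriction on local computation. Steps of different processes are interleaved arbitrarily, an idle process may receive any of its invocations at any time, and the history of every finite execution must belong to $\cO$. The implementation is \emph{wait-free} if no operation takes infinitely many steps.

A \emph{snapshot object} has one entry per process. A process can write its own entry, and can read all entries in one atomic step. Registers and a snapshot object with unbounded entries implement each other in a wait-free way \cite{AAD}, so we use whichever is convenient.

\subsection*{Automata}
A \emph{$\square$--set} $K$ consists of sets $K[r]$ of $r$--cubes, $r\geq0$, and face maps $d^\varepsilon_i:K[r]\to K[r-1]$, for $1\leq i\leq r$ and $\varepsilon\in\{0,1\}$, such that $d^\varepsilon_id^\eta_j=d^\eta_{j-1}d^\varepsilon_i$ for $i<j$. \emph{Lower faces} of a cube are obtained by applying maps $d^0_i$, and \emph{upper faces} by applying maps $d^1_i$. We write $\sigma\leq c$ if $\sigma$ is a lower face of $c$ or equals $c$. The cube $c$ \emph{starts} at the vertex $d^0(c)\leq c$.

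Suppose that the edges of $K$ are labeled by invocations and responses, and that opposite edges of every square have equal labels. Then every direction of a cube has a label. We require that the directions $1,\dotsc,r$ of a cube belong to processes $p_1<\dotsm<p_r$, and from now on we index face maps by processes.

\begin{df}\label{d:Aut}
An \emph{automaton} is a labeled $\square$--set $K$ with an initial vertex $\bO$ and a set of processes $S(x)$ for every vertex $x$, subject to the following conditions.
\begin{enumerate}
\item[(A1)] $S(\bO)=\emptyset$. An invocation edge of $p$ starts at a vertex with $p\notin S$ and adds $p$ to $S$. A response edge of $p$ starts at a vertex with $p\in S$ and removes $p$ from $S$.
\item[(A2)] A cube is determined by its start vertex and its one-dimensional lower faces. Finitely many response edges start at each vertex.
\item[(A3)] Let $c$ be a cube and let $i$ be an invocation of a process $p$ that is neither in $S(d^0(c))$ nor a direction of $c$. Then there is exactly one cube $c\boxtimes i$ with a direction labeled $i$ such that $d^0_p(c\boxtimes i)=c$.
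\end{enumerate}
The automaton \emph{realizes} $\cO$ if the labels along every directed edge path from $\bO$ form a history in $\cO$.
\end{df}

Put $c\cdot i=d^1_p(c\boxtimes i)$. This is the cube $c$ transported along the invocation $i$. The uniqueness in (A3) gives $d^\varepsilon_q(c\boxtimes i)=(d^\varepsilon_qc)\boxtimes i$ for every direction $q$ of $c$, and hence $(c\boxtimes i)\boxtimes j=(c\boxtimes j)\boxtimes i$. Therefore
\begin{equation}\label{e:Transport}
d^\varepsilon_q(c\cdot i)=(d^\varepsilon_qc)\cdot i,\qquad (c\cdot i)\cdot j=(c\cdot j)\cdot i.
\end{equation}
Condition (A3) is a cubical form of the receptivity of concurrent strategies \cite{RW}.

\subsection*{Branching complexes}
A \emph{response cube} is a cube, possibly a vertex, all of whose directions are labeled by responses. By (A2), the response cubes of positive dimension that start at $x$ are the simplices of a finite simplicial complex $B(x)$. The vertex $x$ itself plays the role of the empty simplex. This complex is the response part of the future link, or branching space, of $x$ \cite{Raussen,Gaucher}. We call an automaton \emph{$\alpha$--connected} if every $B(x)$ is $(\alpha(S(x))-2)$--connected.

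\begin{exa}
Given a deterministic sequential type, take as vertices the pairs consisting of a state and a family of pending invocations. A response edge applies one pending invocation to the state. Add only the cubes required by (A3). This automaton realizes the object of Example \ref{x:Type}, and $B(x)$ is a discrete set with $|S(x)|$ points. For $\alpha(P)=\min(|P|,1)$, Theorem \ref{t:Main} thus contains the lock-free form of the universality of consensus \cite{Herlihy}.
\end{exa}

\section{Running an automaton}\label{s:Alg}

Fix an $\alpha$--connected automaton $K$ that realizes $\cO$. This section proves the following.

\begin{prp}\label{p:Suff}
The object $\cO$ has a lock-free implementation in the system with agreement function $\alpha$.
\end{prp}

Topology enters only through the next lemma. Its proof is the usual combination of barycentric agreement and simplicial approximation \cite{BG,HKR}.

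\begin{lem}\label{l:Conv}
For every vertex $x$ with $S(x)\neq\emptyset$ there is a wait-free procedure $\Conv$ that each process of $S(x)$ may call once. Its inputs are response cubes starting at $x$, and its outputs are response cubes of positive dimension starting at $x$. In every execution the outputs form a chain under $\leq$, and every common lower face of all inputs is a lower face of all outputs.
\end{lem}
\begin{proof}
Put $k=\alpha(S(x))$. Let $\cI$ be the finite complex whose simplices are the non-empty sets of at most $k$ response cubes starting at $x$. For $T\in\cI$ let $\bigcap T$ be the greatest common lower face of the members of $T$. Let $\Phi(T)$ be the subcomplex of the barycentric subdivision $\sd B(x)$ spanned by the simplices $\rho\geq\bigcap T$.

If $\bigcap T=x$, then $\Phi(T)=\sd B(x)$. Otherwise $\Phi(T)$ is a cone. In both cases it is $(k-2)$--connected. Moreover, $T\subseteq T'$ implies $\Phi(T)\subseteq\Phi(T')$. Since $\dim\cI\leq k-1$, induction over the skeleta gives a continuous map that sends every simplex $T$ into $\Phi(T)$. A simplicial approximation $\varphi:\sd^N\cI\to\sd B(x)$ has the same property.

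A process first proposes its input to an agreement object for $S(x)$. The values returned form a simplex $T\in\cI$ consisting of inputs. Then it performs $N$ rounds. In each round it writes its current value to a fresh snapshot object, takes a snapshot, and adopts the set of values seen as its new value. The sets seen in one round are nested, so the values after round $j$ form a simplex of $\sd^jT$. Finally the process applies $\varphi$. The outputs form a simplex of $\Phi(T)$, which is the claim.
\end{proof}

\subsection*{Proposals}
The algorithm uses one further snapshot object, to whose entries the processes only append. The records are \emph{proposals} and \emph{announcements}. An announcement is either an operation, identified by its invocation and a serial number, or a \emph{commitment}, which is a proposal marked as final. Let
\[
\emptyset=E_0\subsetneq E_1\subsetneq E_2\subsetneq\dotsm
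\]
be the successive sets of announcements in an execution, each with one element more than the last.

A proposal \emph{answers} certain operations, and $R(E)$ denotes the set of operations answered by the commitments in $E$. A proposal with \emph{epoch} $E=E_l$ is a pair $r=(E,\rho)$, where $\rho$ is a response cube and $S(d^0(\rho))$ is the set of processes that have an operation in $E\setminus R(E)$. A process will announce an operation only after its previous one is answered by a commitment. Hence every direction of $\rho$ corresponds to exactly one operation in $E\setminus R(E)$, and $r$ answers this operation with the label of that direction. Let $R^+(r)$ consist of $R(E)$ and the operations answered by $r$.

Let $E'=E_m$ with $m\geq l$, and assume that $R(E')\subseteq R^+(r)$. The \emph{residual} $r/E'$ is obtained by taking the upper face of $\rho$ in the directions $R(E')\setminus R(E)$, and then transporting it along the operations in $E'\setminus E$. This makes sense. None of the new operations lies in $R(E')$, while the predecessor of each of them, if there is one, does. So they belong to distinct processes, which are idle at the start of that upper face.

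The pair $(E',r/E')$ is a proposal with the same set $R^+$ as $r$, and its answers agree with those of $r$. By (\ref{e:Transport}), for $E\subseteq E'\subseteq E''$ we have
\begin{equation}\label{e:Res}
(E',r/E')/E''=r/E'',\qquad\quad \sigma\leq\rho\implies (E,\sigma)/E'\leq(E,\rho)/E',
\end{equation}
whenever $r/E''$, respectively $(E,\sigma)/E'$, is defined.

Proposals are ordered first by epoch and, within an epoch, by $\leq$. The proposal $(\emptyset,\bO)$ is present in the memory from the beginning.

\subsection*{The algorithm}
A process performs an operation $o$ as follows.
\begin{enumerate}
\item Announce $o$.
\item Take a snapshot and let $E$ be the set of announcements in it. If a commitment in $E$ answers $o$, return this answer.
\item Let $r$ be the greatest proposal in this snapshot whose epoch is not $E$. Compute $\rho=\Conv_E(r/E)$.
\item Write the proposal $(E,\rho)$.
\item Take a snapshot. If its set of announcements is still $E$, announce $(E,\rho)$ as a commitment. In either case go to (2).
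\end{enumerate}
Here $\Conv_E$ is a copy, reserved for the epoch $E$, of the procedure of Lemma \ref{l:Conv} for the start vertex of $r/E$. A process calls it at most once, because the set of announcements is larger than $E$ after step (5). The use of epochs, and the rule of adopting the latest earlier proposal, are borrowed from Paxos \cite{Lamport}.

Call a proposal \emph{timely} if it is written at a moment when the set of announcements equals its epoch. We count $(\emptyset,\bO)$ as timely. By step (5), only timely proposals become commitments. The other processes cannot in general recognize which proposals are timely.

\begin{lem}\label{l:Inv}
The following holds for every $m\geq1$ such that $E_m$ exists.
\begin{enumerate}[\normalfont(a)]
\item The written proposals with epochs before $E_m$ are totally ordered. Let $t\leq r$ be two of them, with $t$ timely. Then $R^+(t)\subseteq R^+(r)$, and $t$ and $r$ agree on every operation that both answer.
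\item If $t_m$ is the greatest timely one among these proposals, then $b_m=t_m/E_m$ is defined.
\item Every input of $\Conv_{E_m}$ is defined and has $b_m$ as a lower face.
\item The cubes of the written proposals with epoch $E_m$ form a chain, and each has $b_m$ as a lower face.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on $m$.

(a) The order is total by (d) for smaller indices. The remaining claims are clear if $t$ and $r$ have the same epoch. Otherwise let $E_l$ be the epoch of $r$. Then $t\leq t_l$, so the claims hold for $t$ and $t_l$. By (d), we have $R^+(t_l)=R^+(E_l,b_l)\subseteq R^+(r)$. An operation answered by both $t$ and $r$ lies in $R^+(t_l)\setminus R(E_l)$. It is therefore answered by $t_l$ and is a direction of $b_l$, so all the answers coincide.

(b) Every commitment in $E_m$ is timely and has an epoch before $E_m$. Hence $R(E_m)\subseteq R^+(t_m)$ by (a).

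(c) Consider an input $r/E_m$. The snapshot in step (2) was taken while the set of announcements was $E_m$, so it contained all timely proposals of earlier epochs. Thus $r\geq t_m$, and $r/E_m$ is defined by (a) and (b). If $r$ and $t_m$ have the same epoch, then $b_m\leq r/E_m$ by (\ref{e:Res}). Otherwise $r$ has a later epoch $E_l$, with $l<m$. Then $t_l=t_m$, and $t_m/E_l$ is a lower face of the cube of $r$ by (d). Both parts of (\ref{e:Res}) now give $b_m\leq r/E_m$.

(d) By (c), all inputs start at $d^0(b_m)$. Every caller has an operation in $E_m\setminus R(E_m)$, so it belongs to $S(d^0(b_m))$. The claim follows from Lemma \ref{l:Conv}.
\end{proof}

\begin{proof}[Proof of \ref{p:Suff}]
We first show that the history $H$ of a finite execution belongs to $\cO$. Put $x_0=\bO$, $x_m=d^0(b_m)$ and $c_m=t_{m+1}/E_m$. Either $t_{m+1}$ has epoch $E_m$ or $t_{m+1}=t_m$, and in both cases $c_m$ starts at $x_m$. By (\ref{e:Res}),
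\[
b_{m+1}=(E_m,c_m)/E_{m+1}.
\]
If the new announcement in $E_{m+1}$ is an operation, then its invocation edge leads from $x_m$ to $x_{m+1}$. If it is a commitment, then $x_{m+1}$ is reached from $x_m$ along edges of $c_m$ in the directions $R(E_{m+1})\setminus R(E_m)$. Together these edges form a path from $\bO$. Its history $H'$ belongs to $\cO$.

Place the edges between $x_m$ and $x_{m+1}$ at the moment when $E_{m+1}$ appears. Every operation is invoked before it is announced. Suppose that an operation $o$ returns the answer given by a commitment $t$. Then $o\in R(E_{m+1})\setminus R(E_m)$ for some set $E_{m+1}$ that appeared before the return. Since $t$ answers $o$, its epoch is at most $E_m$, and so $t\leq t_{m+1}$. By Lemma \ref{l:Inv}(a), the answer is the label of the corresponding edge of $c_m$. Lemma \ref{l:Reorder} now shows that $H\in\cO$.

Suppose next that only finitely many operations return in an infinite execution. Then only finitely many are invoked. If a process commits $r$ and later $r'=(E',\rho')$, then
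\[
R^+(r)\subseteq R(E')\subsetneq R^+(r'),
\]
because $\rho'$ has positive dimension. So there are only finitely many commitments, and there is a last set of announcements $E$. Some process takes infinitely many steps in one operation. Since $\Conv$ is wait-free, this process executes step (2) after $E$ has appeared. It then commits a proposal with epoch $E$. This is a new announcement, a contradiction.
\end{proof}

\section{The automaton of an implementation}\label{s:Nec}

Fix a lock-free implementation of $\cO$ in the system with agreement function $\alpha$. This section proves the following.

\begin{prp}\label{p:Nec}
The object $\cO$ is realized by an $\alpha$--connected automaton.
\end{prp}

We may assume that the registers are replaced by one snapshot object, and that every access to it is a \emph{scan}: the process writes everything it knows and then takes a snapshot. We may also assume that a process proposes everything it knows, since the value it intended to propose can be recovered from this. Finally, we assume that every operation performs at least one scan.

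\subsection*{Events and configurations}
An \emph{event} of a process $p$ is a non-empty sequence that lists the invocations and the results of calls that $p$ has received. The program of $p$ determines whether an event is \emph{scanning}, \emph{proposing} to a particular agreement object, or \emph{returning} a particular response. Events are generated recursively by three rules.
\begin{itemize}
\item The empty sequence, or a returning event of $p$, may be extended by an invocation of $p$.
\item A scanning event $e$ may be extended by a finite set $V\ni e$ of scanning events, called a \emph{view}.
\item An event proposing to an object $A$ may be extended by an event proposing to $A$, called a \emph{result} of $A$.
\end{itemize}
The \emph{causes} of the new event are the event that was extended, if any, together with the members of the view or the result. They generate a strict partial order $\prec$, in which every event has finitely many predecessors. Note that
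\begin{equation}\label{e:Max}
\text{a returning event is a cause only of its extensions by invocations.}
\end{equation}

\begin{df}
A \emph{configuration} is a finite set $X$ of events, closed under causes, such that
\begin{enumerate}
\item[(C1)] the events of each process in $X$ are prefixes of one sequence,
\item[(C2)] any two views in $X$ are comparable under inclusion,
\item[(C3)] an agreement object for $P$ has at most $\alpha(P)$ different results in $X$.
\end{enumerate}
Let $S(X)$ be the set of processes whose last event in $X$ is scanning or proposing.
\end{df}

A subset of a configuration that is closed under causes is again a configuration. An event is \emph{visible} if it ends with an invocation or is returning. It is then labeled by this invocation or by the response returned.

\begin{lem}\label{l:Exec}
Let $e_1,e_2,\dotsc$ be a finite or infinite sequence of distinct events whose initial segments are configurations. Then there is an execution in which all these events occur, and whose history is the sequence of labels of the visible ones.
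\end{lem}
\begin{proof}
Let $e_j$ occur at time $j$, and let a call to an agreement object last from the proposing event to its extension. These calls behave correctly, by (C3) and because causes come first.

It remains to place the writes and the snapshots. For a view $V$ let $\mu(V)$ be the time of its latest member, plus $|V|/(|V|+1)$. By (C2) the views form a chain, on which $\mu$ is strictly increasing. Perform the snapshots of all scans with view $V$ at time $\mu(V)$. Just before them, perform the writes of those members of $V$ that lie in no smaller view.

Then each snapshot sees exactly the writes in its view. The scan leading from $e$ to its extension by $V$ writes after the time of $e$, and writes before its own snapshot because $e\in V$. The snapshot precedes the extension, which is later than all members of $V$.
\end{proof}

\subsection*{Links}
For a configuration $X$ let $L(X)$ be the following finite simplicial complex. A simplex is a non-empty set $\tau$ of events outside $X$, none ending with an invocation, such that all their causes lie in $X$ and $X\cup\tau$ is a configuration. By (C1), the vertices of a simplex extend the last events of distinct processes of $S(X)$.

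The next lemma is the familiar whiskering argument, compare \cite{CN}.

\begin{lem}\label{l:Whisker}
Let $L$ be a finite complex whose vertices are colored by a set $Q$, with distinct colors in every simplex. Assume that for every $q\in Q$ there is a vertex $t_q$ of color $q$ that can be added to every simplex in which this color is absent. Then $L$ is $(|Q|-2)$--connected.
\end{lem}
\begin{proof}
For a possibly empty simplex $\sigma$ containing no $t_q$, let $F_\sigma$ be obtained by adding $t_q$ for all absent colors. These are the facets of $L$, and each has $|Q|$ vertices. List them in order of increasing $|\sigma|$. A face of $F_\sigma$ that misses some $v\in\sigma$ lies in the earlier facet $F_{\sigma\setminus\{v\}}$. A face that contains $\sigma$ lies in no earlier facet. So this list is a shelling.
\end{proof}

\begin{lem}\label{l:Link}
The complex $L(X)$ is $(\alpha(S(X))-2)$--connected.
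\end{lem}
\begin{proof}
Divide $S(X)$ into groups according to the object that each process is about to access. Conditions (C2) and (C3) never involve two groups, so $L(X)$ is the join of the subcomplexes $L_Q$ spanned by the groups $Q$. Since $\alpha$ is subadditive, it suffices to show that $L_Q$ is $(\alpha(Q)-2)$--connected. Note that $\alpha(Q)\leq|Q|$.

If $Q$ is the scanning group, let $W$ be the set of all scanning events in $X$. It contains every view that occurs in $X$ or in $L(X)$. So Lemma \ref{l:Whisker} applies, with $t_q$ the extension by $W$ of the last event of $q$.

Now let $Q$ propose to an object $A$ for $P\supseteq Q$. If $A$ already has a result in $X$, then the extensions by this result serve as the vertices $t_q$. If not, let $J$ be the join, over $q\in Q$, of the non-empty sets of vertices of color $q$. It is $(|Q|-2)$--connected. The complex $L_Q\subseteq J$ contains every simplex of $J$ with at most $\alpha(P)$ vertices. Hence it is $(\min(|Q|,\alpha(P))-2)$--connected, and this minimum is at least $\alpha(Q)$.
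\end{proof}

\subsection*{Hiding the internal events}
We now define the automaton $K$. Its vertices are the sets of visible events of configurations, and $\bO=\emptyset$. For a vertex $x$, its closure $\dn x$ under causes is the least configuration with visible part $x$. Put $S(x)=S(\dn x)$.

A cube is a pair $(x,\tau)$, where $\tau$ is a set of visible events of distinct processes, disjoint from $x$, such that $x\cup\tau'$ is a vertex for every $\tau'\subseteq\tau$. If $e\in\tau$ belongs to $p$, put
\[
d^0_p(x,\tau)=(x,\tau\setminus\{e\}),\qquad d^1_p(x,\tau)=(x\cup\{e\},\tau\setminus\{e\}).
\]

\begin{proof}[Proof of \ref{p:Nec}]
Condition (A1) and the first part of (A2) are clear. In the situation of (A3), the process $p$ has the same last event in all configurations $\dn(x\cup\tau')$, and this event is returning, unless $p$ has no events at all. Its extension by $i$ can be added to each of these configurations, and by (C1) no other event labeled $i$ can. This proves (A3).

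An edge path from $\bO$ gives an increasing chain of configurations $\dn x_j$, each with one more visible event. Refine it by adding one event at a time in an order compatible with $\prec$. Lemma \ref{l:Exec} then shows that $K$ realizes $\cO$.

Fix a vertex $x$ and put $k=\alpha(S(x))$. Let $F$ be the poset of configurations that contain $\dn x$ and have no further invocations. Every member of $F$ is reached from $\dn x$ by adding one event at a time, with finitely many choices at each stage. By Lemma \ref{l:Exec}, an infinite sequence of such additions would give an infinite execution with finitely many responses. This contradicts lock-freedom, so $F$ is finite by K\H{o}nig's lemma. It is contractible because it has a least element.

For $X\in F$ let $\tau(X)$ be the set of returning events in $X\setminus x$, and let $F_+=\{X\in F\mid\tau(X)\neq\emptyset\}$. The members of $\tau(X)$ belong to distinct processes and are maximal in $X$ by (\ref{e:Max}). Any of them may therefore be removed, so $(x,\tau(X))$ is a response cube. Conversely, a response cube $(x,\tau)$ gives $\dn(x\cup\tau)\in F$. Both assignments are monotone, and
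\[
\tau(\dn(x\cup\tau))=\tau,\qquad \dn(x\cup\tau(X))\subseteq X.
\]
Hence $B(x)$ is finite, which completes (A2), and $B(x)\simeq F_+$.

Similarly, $F_{>X}\simeq L(X)$ for every $X\in F$. Indeed, send $Y>X$ to the set of $\prec$--minimal elements of $Y\setminus X$, and send a simplex $\tau$ to $X\cup\tau$. These maps are monotone, one composite is the identity, and the other is below the identity.

The subset $F_+$ is closed upwards. Add the remaining elements of $F$ to it one at a time, larger ones first. Adding $X$ attaches a cone along $F_{>X}$. Since $S(X)=S(x)$ for $X\notin F_+$, Lemma \ref{l:Link} shows that $F_{>X}$ is $(k-2)$--connected. Thus the pair $(F,F_+)$ is $(k-1)$--connected. As $F$ is contractible, $B(x)\simeq F_+$ is $(k-2)$--connected.
\end{proof}

\section{Applications}

\subsection*{Execution spaces}
Let $\vP(K)_x^y$ denote the space of directed paths from $x$ to $y$ in the geometric realization of $K$. One might expect the homotopy of these spaces to take part in a criterion for computability. The next statement shows that it need not.

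\begin{prp}
The automaton in Theorem \ref{t:Main} can be chosen so that $\vP(K)_x^y$ is empty or contractible for all vertices $x,y$. In particular, its braid representations and its positive-degree characteristic classes in the sense of \cite{PZ} are trivial.
\end{prp}
\begin{proof}
Take the automaton of Section \ref{s:Nec}. There are no paths unless $x\subseteq y$. In that case the vertices between $x$ and $y$ correspond to the $\prec$--lower subsets of $y\setminus x$. So the paths from $x$ to $y$ are the monotone paths from $(0,\dotsc,0)$ to $(1,\dotsc,1)$ in
\[
\{u\in[0,1]^{y\setminus x}\mid \text{$u_e>0$ and $e'\prec e$ imply $u_{e'}=1$}\}.
\]
This set is closed under coordinatewise maxima $\vee$ and minima $\wedge$. Fix one such path $\gamma$, extended by constants outside $[0,1]$. The formula $\beta_s(t)=(\beta(t)\vee\gamma(t-s))\wedge\gamma(t+s)$ deforms every path $\beta=\beta_1$ to $\gamma=\beta_0$.
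\end{proof}

\subsection*{Allocation from lists}
In the \emph{$\ell$--list allocation object}, an invocation gives up the name that the process holds, if any, and submits a list of $\ell$ names. The response must be a name from this list that no other process holds. This is a variant of long-lived renaming.

\begin{prp}\label{p:List}
Let $k=\alpha(\{1,\dotsc,n\})$. If $\ell\geq n+k-1$, then $\ell$--list allocation has a lock-free implementation in the system with agreement function $\alpha$.
\end{prp}
\begin{proof}
Consider the directed graph whose vertices are a start vertex, the lists and the names. It has invocation edges from the start vertex and from every name to every list, and response edges from every list to its members. In the $n$-th power of this graph, keep the cubes that have no vertex with two coordinates equal to the same name. This is an automaton that realizes the object.

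If $|S(x)|=s$, then $B(x)$ is the complex of partial systems of distinct representatives of $s$ lists, each with at least $s+k-1$ free names. Since $\alpha(S(x))\leq\min(s,k)$, it suffices to show that every such complex is $(\min(s,k)-2)$--connected. We use induction on $s$, for all $k\geq0$. There is nothing to prove if $s=0$ or $k=0$.

Start with the star of a vertex $(p,c)$, which is contractible. First add the vertices $(p,c')$ with $c'\neq c$. Each is attached along the complex of the other $s-1$ lists with $c$ and $c'$ deleted. Then add the vertices $(q,c)$ with $q\neq p$. Each is attached along the complex of $s-1$ lists with $c$ deleted. By induction all these complexes are $(\min(s,k)-3)$--connected, and the claim follows.
\end{proof}

\begin{exa}
For two processes with registers, Proposition \ref{p:List} requires $\ell\geq3$. Lists of size two do not suffice, already when there are three names. Suppose that an automaton as in Theorem \ref{t:Main} exists.

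A process running alone from $\bO$ can obtain at least two different names as its list varies. So there are lists $L_1,L_2$ for which both processes can obtain the same name $c$. After both invocations, the branching graph contains a walk between these two responses. The name of process $1$ must change along this walk. Hence some response of process $2$ is adjacent to two responses of process $1$ with different names.

Follow this response of process $2$, and let process $2$ then submit $L_1$. The new branching graph still contains the two responses of process $1$. Every edge of it divides $L_1$ between the two processes, so the name of process $1$ is constant on components. The graph is disconnected, a contradiction.

The last invocation is essential. If each process asks only once, lists of size two suffice. Process $1$ takes its smaller name and process $2$ its larger name when they run alone or have equal lists, and for different lists the graph of all legal pairs is connected.
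\end{exa}

\subsection*{Two processes and solenoids}
Solvability of finite tasks is decidable for two processes \cite{BMZ}, although not for three \cite{GK}. For objects, the conditions at different vertices interact over unbounded distances even when $n=2$. Undecidability results for objects with infinitely many states go back to \cite{JT}. The types below have finitely many states, invocations and responses.

\begin{prp}\label{p:Orbit}
Let $\Lambda$ be the group generated by affine automorphisms $f_1,\dotsc,f_r$ of $\Z^d$, and let $a,b\in\Z^d$. From these data one can compute a finite sequential type for two processes whose object $\cO$ has the following properties.
\begin{enumerate}[\normalfont(a)]
\item If $b\in\Lambda a$, then $\cO$ has a wait-free implementation from registers.
\item If $b$ is congruent modulo $2^T$ to an element of $\Lambda a$, then some wait-free register program implements $\cO$ in all executions with at most $T$ invocations.
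\item If $\cO$ has a lock-free implementation from registers, then $b\in\Lambda a$.
\end{enumerate}
\end{prp}

We begin with the graphs that describe binary arithmetic with carries. Let $D=\{0,1\}^d$, and let $(a_m)_{m\geq1}$ and $(b_m)_{m\geq1}$ be the sequences of $2$--adic digits of $a$ and $b$. They are eventually constant. Write $f_i(x)=A_ix+c_i$ and choose an integer $C$ larger than the maximum norms of all $c_i$ and all $A_i\delta$, $\delta\in D$. Let $Q$ be the finite set of maps $x\mapsto A_ix+c$ with $c\in\Z^d$ and $\|c\|\leq C$. For $q\in Q$ and $\delta\in D$ there are unique $q'\in Q$ and $\delta'\in D$ such that
\begin{equation}\label{e:Carry}
q(\delta+2x)=\delta'+2q'(x)\qquad\text{for all $x\in\Z^d$.}
\end{equation}

Let $\Gamma$ be the graph with vertex set $D$ and with an edge from $\delta$ to $\delta'$ for each pair $(q,\delta)$. Let $\Delta$ be the wedge of circles indexed by $Q$, and let $\Delta_0\subseteq\Delta$ consist of the circles $f_1,\dotsc,f_r$. Define $g,h:\Gamma\to\Delta$ by sending the edge $(q,\delta)$ to the circles $q$ and $q'$, respectively. Then $g$ is a covering. Divide every edge into three, so that both graphs and both maps become simplicial. A \emph{cell} is a vertex or a closed edge of the subdivided graph.

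Each process has a single invocation. Number the calls to the type consecutively by $j=1,2,\dotsc$. Call number $j$ does the following.
\begin{itemize}
\item If $j\geq2$, it chooses a cell $e_{j-1}$ of $\Gamma$, subject to $g(e_1)\subseteq\Delta_0$ and $g(e_{m+1})=h(e_m)$. If the first $j$ calls are all made by process $1$, then $e_{j-1}$ must contain $a_{j-1}$. If they are all made by process $2$, it must contain $b_{j-1}$.
\item It chooses $\ell\in\{j,j+1\}$. It returns $\ell\bmod6$ and a list $(v_{\ell-7},\dotsc,v_{\ell-2})$, in which $v_m$ is a vertex of $e_m$, or is blank if $m<1$.
\end{itemize}
A choice always exists because $g$ is a covering. The type is finite, since it need only remember the last seven cells, the set of callers, the residue of $j$, and $j$ itself up to a fixed bound.

\begin{proof}[Proof of \ref{p:Orbit}]
(a) and (b). By (\ref{e:Carry}), applying $f_i$ to a vector moves each of its digits along one edge of $\Gamma$, and the image under $h$ of the $m$-th edge is the image under $g$ of the next. Choose $f\in\Lambda$ such that $f(a)$ equals $b$, respectively is congruent to $b$. Writing $f$ in the generators, we obtain paths $z_m:[0,1]\to\Gamma$ from $a_m$ to the $m$-th digit of $f(a)$ such that $gz_1$ lies in $\Delta_0$ and $hz_m=gz_{m+1}$.

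Give the subdivided edges length $1$. Choose a non-decreasing integer function $N$ with $N(1)=0$ such that $z_m(\theta)$ and $z_m(\theta')$ are at distance less than $1/2$ whenever $m<\ell$ and $|\theta-\theta'|\leq2^{-N(\ell)}$.

The processes run the standard approximate agreement, starting with the values $0$ and $1$, respectively. In each round a process writes its value to a fresh register, reads the corresponding register of the other process, and passes to the average if it finds a value there. The values after round $t$ differ by at most $2^{-t}$, and all later values lie between them. In its $c$-th operation a process
\begin{enumerate}
\item completes all rounds up to $N(c)$,
\item writes $c$ to its counter, reads the counter $c'$ of the other process (initially $0$), and puts $\ell=c+c'$,
\item completes all rounds up to $N(\ell)$, and returns $\ell\bmod6$ together with vertices $v_m$ nearest to $z_m(\theta)$, where $\theta$ is its current value.
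\end{enumerate}

Given a finite execution, let the pending operations finish. Then let both processes continue the agreement beyond all rounds used so far, and let $\theta_*$ be the final value of process $1$. Order the operations by their reads in step (2), and let $e_m$ be the smallest cell containing $z_m(\theta_*)$. Then $g(e_1)\subseteq\Delta_0$ and $g(e_{m+1})=h(e_m)$.

When a process reads $c'$, the other has made $c'$ or $c'-1$ such reads. So the operation with number $j$ has $\ell\in\{j,j+1\}$. Each returned vertex $v_m$ is at distance less than $1$ from $z_m(\theta_*)$, so it lies in $e_m$. Finally, suppose that the first $j\geq2$ operations belong to process $1$. Since $N(1)=0$, process $2$ takes part in no round before the $j$-th read. So process $1$ still has the value $0$ after round $N(j)$, and $a_{j-1}\in e_{j-1}$. The same argument applies to process $2$, because $z_{j-1}(1)=b_{j-1}$ for all $j$, respectively for $j\leq T$. We have found a linearization.

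(c) Let $K$ be an automaton given by Theorem \ref{t:Main}. A \emph{step} is a response edge followed by the next invocation of the same process. A \emph{run} is a path from $\bO$ consisting of the two invocations followed by steps. At the end of every run the branching complex is a connected graph. Two runs with equally many steps are \emph{neighbors} if
\begin{enumerate}[(i)]
\item they differ at most in the last step, or
\item they end at the same vertex, and their histories differ by an exchange of two consecutive steps of different processes.
\end{enumerate}
For $p=1,2$ fix an infinite path from $\bO$ on which only $p$ moves. Transporting it along the invocation of the other process gives runs $s^p_T$ with $T$ steps.

We construct sequences $\Pi_T$ of runs with $T$ steps, leading from $s^1_T$ to $s^2_T$, in which consecutive runs are neighbors. Put $\Pi_1=(s^1_1,s^2_1)$. To obtain $\Pi_{T+1}$, extend every run of $\Pi_T$ by a step that depends only on its end vertex. Neighbors of kind (ii) remain neighbors. For neighbors $\pi w$ and $\pi w'$ of kind (i), choose a walk $w=w_0,\dotsc,w_l=w'$ in the branching graph at the end of $\pi$, and insert between their extensions the runs
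\[
\pi w_0w_1,\quad \pi w_1w_0,\quad \pi w_1w_2,\quad\pi w_2w_1,\quad\dotsc,\quad \pi w_lw_{l-1}.
\]
Here $\pi w_iw_{i+1}$ and $\pi w_{i+1}w_i$ go around the square spanned by $w_i$ and $w_{i+1}$, and they are neighbors of kind (ii) by (\ref{e:Transport}). Finally add $s^1_{T+1}$ and $s^2_{T+1}$ at the two ends. Up to repetitions, $\Pi_T$ and $\Pi_{T+1}$ have the same sequence of prefixes with $T-1$ steps.

Let $m\geq1$ and let $\pi$ be a run with at least $m+5$ steps. Two of the steps $m+2$, $m+3$, $m+4$ belong to the same process, so some operation is both invoked and answered within them. Take the first such operation, and the number $\ell\in[m+2,m+7]$ with the residue that it returns. Let $u_m(\pi)$ be the entry of its list that has index $m$ for this $\ell$.

We claim that $u_m(\pi')\in e_m$ whenever $\pi'$ is $\pi$ or a neighbor of $\pi$, and $(e_m)$ are the cells of a linearization of $\pi$. The operation that defines $u_m(\pi')$ occurs in $\pi$ with the same response. There it is invoked in step $m+1$ or later, and answered in step $m+5$ or earlier. So its number in the linearization lies in $[m+2,m+6]$, and its $\ell$ lies in $[m+2,m+7]$. This $\ell$ is determined by its residue, which proves the claim.

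Moreover, $s^1_T$ has a linearization in which only process $1$ calls, namely that of the path from which it was transported. In it $a_m\in e_m$, and likewise for $s^2_T$ and $b_m$. Consequently, for $\Pi_T=(\pi_0,\dotsc,\pi_M)$ with $T\geq m+5$, the vertices
\[
a_m,\ u_m(\pi_0),\ \dotsc,\ u_m(\pi_M),\ b_m
\]
form a walk $\gamma_m$ in $\Gamma$. Up to repetitions it does not depend on $T$, because $u_m$ depends only on the first $m+4$ steps. The loop $g\gamma_1$ lies in $\Delta_0$. For $T\geq m+6$, corresponding pairs of consecutive vertices of $\gamma_m$ and $\gamma_{m+1}$ lie in the cells $e_m$ and $e_{m+1}$ of one linearization. Since $h(e_m)=g(e_{m+1})$, the loops $h\gamma_m$ and $g\gamma_{m+1}$ are homotopic relative to the base point.

A homotopy class of based loops in $\Delta$ determines an affine automorphism, by composing the labels of the circles traversed. Let $\varphi_m$ be the one determined by $g\gamma_m$. Then $\varphi_1\in\Lambda$, and (\ref{e:Carry}) applied along $\gamma_m$ gives
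\[
\varphi_m(a_m+2x)=b_m+2\varphi_{m+1}(x).
\]
Hence $\varphi_1(a)\equiv b$ modulo every power of $2$, and $\varphi_1(a)=b$.
\end{proof}

\begin{cor}\label{c:Two}
{\ }
\begin{enumerate}[\normalfont(a)]
\item There is a finite sequential type for two processes that has, for every $T$, a wait-free register implementation correct up to $T$ invocations, but has no lock-free register implementation.
\item It is undecidable whether a finite sequential type for two processes has a lock-free register implementation. The same holds for wait-free implementations.
\end{enumerate}
\end{cor}
\begin{proof}
(a) Take $d=1$, $f_1(x)=x+3$, $a=0$ and $b=1$.

(b) By Mihailova's theorem \cite{Mihailova}, the product of two free groups of rank two has a finitely generated subgroup $\Lambda$ with undecidable membership problem. This product embeds in $\mathrm{SL}_4(\Z)$. Let $\Lambda$ act on the $4\times4$ integer matrices by left multiplication, let $a$ be the identity matrix, and let $b$ be the matrix whose membership is in question.
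\end{proof}

In part (a), the sequences $(z_m)$ with $g(z_1)\in\Delta_0$ and $h(z_m)=g(z_{m+1})$ form the dyadic solenoid, and $a$ and $b$ lie in different path components of it. An implementation for boundedly many operations needs only a path in one of the circles that approximate the solenoid. An implementation for unboundedly many needs a path in the solenoid itself. So no criterion that examines each bounded number of operations separately can replace Theorem \ref{t:Main}.

\end{document}
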